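\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}

\title{A necessary and sufficient condition for the uniform ensemble controllability of quantum systems with drift and bounded controls}
\author{Claude}
\date{Autonomous unpublished manuscript}

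\begin{document}
\maketitle

\begin{abstract}
A closed $n$-level quantum system is controllable if and only if it satisfies the Lie algebra rank condition. The proof uses recurrence to reverse the drift. For a continuum of systems driven by a common field recurrence is lost, and uniform controllability results have relied on large controls or on special structure.

We prove that an arbitrary compact ensemble of systems on ${\rm SU}_n$ is approximately controllable, uniformly in the parameter, if and only if each subfamily with at most two members is controllable. There is no assumption on the spectrum of the drift or on the number of unknown parameters, and the controls may be arbitrarily small. In particular, we characterize the ensembles in which every quantum gate can be implemented robustly. The proof combines a local time reversal with the construction of long pulse sequences whose effect can be described by much shorter ones.
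\end{abstract}

\section{Introduction}

Consider a family of $n$-level systems, $n\ge2$, whose propagators satisfy
\begin{equation}\label{sys}
i\frac{d}{dt}M(\theta,t)=\Big(H_0(\theta)+\sum_{k=1}^m u_k(t)H_k(\theta)\Big)M(\theta,t),\qquad M(\theta,0)=I.
\end{equation}
The unknown parameter $\theta$ belongs to a compact metric space $\Theta$. The matrices $H_k(\theta)$ are Hermitian, traceless, and continuous in $\theta$ (a trace would only contribute a global phase). The control $u$ does not depend on $\theta$. It takes values in a set $U\subset\R^m$, of which we only assume that it is not contained in an affine hyperplane.

Write $G={\rm SU}_n$ and $\g=\mathfrak{su}_n$, and let $|\cdot|$ be the operator norm. Every propagator $M(\cdot,T)$ lies in the group $\F$ of continuous maps $\Theta\to G$ that are homotopic to a constant. If $\Theta$ is contractible, then $\F=C^0(\Theta,G)$. The problem of uniform ensemble controllability reads as follows.

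\medskip
\noindent{\bf P}: \emph{Given $M_F\in\F$ and $\eps>0$, find $T\geq 0$ and $u\in L^\infty([0,T],U)$ such that}
\[
\max_{\theta\in\Theta}|M(\theta,T)-M_F(\theta)|<\eps .
\]

\subsection{Finite ensembles}

For finite $\Theta$, system \eqref{sys} is right-invariant on a compact Lie group. Its drift is recurrent, so controllability is equivalent to the Lie algebra rank condition \cite{JS}. Since $\g$ is simple, it suffices to test this condition on pairs of members \cite{BST,Dirr}. These results give no control on the propagators between the points of a finite sample, so one cannot pass to the limit.

\subsection{Continuous ensembles and the drift}

For a continuum of parameters, the flow $t\mapsto e^{-itH_0(\cdot)}$ is in general not recurrent in $\F$. The closure of the reachable set is a semigroup, and the difficulty is to prove that it is a group.

For the Bloch equation with two controls, Li and Khaneja \cite{LK} reversed the drift by a population inversion; see also \cite{BCR}. Robin, Augier, Boscain, and Sigalotti \cite{RABS} obtained such an inversion with one bounded control, by combining the rotating wave and adiabatic approximations. This solves {\bf P} for a qubit whose largest resonance frequency is less than three times the smallest one. For $n$ levels, adiabatic methods yield transfers between eigenstates under assumptions on the eigenvalue intersections \cite{AuBS} or on the separation of the frequency ranges \cite{LBS}. Lie-algebraic methods give sufficient conditions for driftless systems and for systems with many suitably structured controls \cite{AgBS,Chen,ZL}.

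The survey \cite[Sections 2.1 and 2.2.5]{Koch} points out that a criterion comparable to the rank condition is missing for continuous ensembles, and it lists the treatment of the drift as an open problem.

\subsection{Statement of the controllability result}

We call the member $\theta$ \emph{controllable} if $iH_0(\theta),\dots,iH_m(\theta)$ generate $\g$. We say that an automorphism $\phi$ of $\g$ \emph{sends $\theta$ to $\theta'$} if $\phi(iH_k(\theta))=iH_k(\theta')$ for $k=0,\dots,m$. In terms of Hamiltonians, the automorphisms are the maps $H\mapsto VHV^{-1}$ and $H\mapsto -V\bar HV^{-1}$ with $V$ unitary.

\begin{theorem}\label{main}
The following properties are equivalent.
\begin{enumerate}
\item[(a)] Problem {\bf P} has a solution for every $M_F\in\F$ and every $\eps>0$.
\item[(b)] Every member is controllable and, for all $\theta\ne\theta'$, the pairs $(iH_k(\theta),iH_k(\theta'))$, $k=0,\dots,m$, generate $\g\oplus\g$.
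\item[(c)] Every member is controllable, and no automorphism of $\g$ sends a parameter $\theta$ to a parameter $\theta'\neq\theta$.
\end{enumerate}
When they hold, the control can be taken piecewise constant, with values in any prescribed set of $m+1$ affinely independent points of $U$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item The criterion does not depend on $U$. For $m=1$, a control switching between any two distinct values is enough.
\item The eigenvalues of the drift may cross, and the frequency ranges may overlap in any way.
\item Under (b), the reversed drift $e^{iH_0(\cdot)}$ is reached with uniform error $\eps$ in time $\eps^{-o(1)}$. This follows from the theorem and Lemma~\ref{local}(ii) with $K=\Theta$. We give no estimate of how the constants depend on the ensemble.
\end{itemize}
\end{remark}

Section~\ref{sec:appl} contains some consequences of Theorem~\ref{main}. The proof occupies Section~\ref{sec:proof} and is outlined in Section~\ref{sec:idea}.

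\section{Application to robust control problems}\label{sec:appl}

We first remove the frequency restriction from the ensemble controllability theorem of \cite{RABS}.

\begin{corollary}
Let $\Theta=[v_0,v_1]\times[\delta_m,\delta_M]$ with $E+v_0>0$ and $\delta_m>0$. Let $H_0(\alpha,\delta)=(E+\alpha)\sigma_z$ and $H_1(\alpha,\delta)=\delta\sigma_x$. If $U\subset\R$ has at least two points, then {\bf P} is solvable for every $M_F\in C^0(\Theta,{\rm SU}_2)$.
\end{corollary}

\begin{proof}
Every member is controllable. Automorphisms preserve the norms $|H_0|=E+\alpha$ and $|H_1|=\delta$, so (c) holds.
\end{proof}

In applications the target is often one gate, independent of $\theta$.

\begin{corollary}\label{gates}
Problem {\bf P} is solvable for all constant targets and all $\eps>0$ if and only if every member is controllable and no automorphism other than the identity sends a parameter to a parameter.
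\end{corollary}

\begin{proof}
For sufficiency, apply Theorem~\ref{main} with $\Theta$ replaced by its image under $(H_0,\dots,H_m)$. Conversely, every member is controllable by the theorem applied to one point. If $\phi$ sends $\theta$ to $\theta'$, the corresponding automorphism of $G$ maps $M(\theta,T)$ to $M(\theta',T)$. It therefore fixes every constant target.
\end{proof}

The next statement concerns the type of system studied in \cite{LBS}. It gives all gates, and the ranges of the different transition frequencies may overlap.

\begin{corollary}
Let $n\ge3$, $m=1$, and $\Theta$ be connected. Assume that, for each $\theta$, the matrix $H_0(\theta)$ is diagonal with entries $E_1<\dots<E_n$, the differences $E_k-E_j$, $j<k$, are pairwise distinct, and the entries $H_1(\theta)_{j,j+1}$ are positive. Then {\bf P} is solvable for all constant targets.
\end{corollary}

\begin{proof}
Polynomials in $\ad_{iH_0}$ applied to $iH_1$ give $i\sigma_x$ and $i\sigma_y$ in each block $(j,j+1)$, so every member is controllable. If $H\mapsto VHV^{-1}$ sends $\theta$ to $\theta'$, the ordering of the $E_j$ forces $V$ to be diagonal. The positivity assumption then forces it to be scalar. An automorphism of the second type would change the sign of $(E_2-E_1)-(E_n-E_{n-1})$. This is impossible, since that function does not vanish on the connected set $\Theta$.
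\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

By Goursat's lemma, a proper subalgebra of $\g\oplus\g$ that projects onto both factors is the graph of an automorphism. Hence (b) and (c) are equivalent.

Assume (a) and fix $\theta\neq\theta'$. Evaluation at $(\theta,\theta')$ maps $\F$ onto $G\times G$. The pairs in (b) therefore generate the Lie algebra of a dense connected subgroup of $G\times G$. This algebra is invariant under the adjoint action, so it is an ideal, and by density it equals $\g\oplus\g$. The same argument applies to one member. Thus (a) implies (b).

From now on we assume (b) and prove (a).

\subsection{Words and their cost}

Fix affinely independent points $u^0,\dots,u^m\in U$ and set $A_j=-i(H_0+\sum_k u^j_kH_k)$. The $A_j$ have the same linear span as the $iH_k$. An \emph{$A$-word} is a finite product of \emph{letters} $e^{tA_j}$ with $|t|\le1$. It is \emph{positive} if every $t$ is nonnegative. Positive words are propagators of \eqref{sys}, and we must show that they are dense in $\F$.

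Unless they are called fixed, the objects below may depend on a real parameter $\la\to\infty$. All lengths and scales are bounded by a fixed power of $\la$. We write $f\simeq f'$ if $\sup|f-f'|=O(\la^{-k})$ for every $k$. When an object carries additional indices, such as a time $t$ or the center of a ball, all estimates are understood to be uniform in them.

\begin{definition}
Given an alphabet of $G$-valued maps, stable under inversion, and $\ell\ge1$, we write $\cost(f)\preceq\ell$ if $f\simeq w$ for some word $w$ with at most $\la^{o(1)}\ell$ letters. For a $\g$-valued map $X$, the notation $\cost(X)\preceq\ell$ means that $\cost(e^{tX})\preceq\ell$ for $|t|\le1$. A map of cost $\preceq1$ is called \emph{tame}.
\end{definition}

By a diagonal argument, it suffices to find, for all $k,\eps>0$ and all large $\la$, a word with at most $\la^\eps\ell$ letters and error at most $\la^{-k}$. Since the norm is unitarily invariant, errors and costs add under products. In particular, tame $G$-valued maps form a group.

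\begin{lemma}\label{trotter}
The following holds for any alphabet.
\begin{enumerate}
\item[(i)] Let $\sum_j\sup|X_j|\le\Lambda$, with $\Lambda\ge1$. If the ordered products $\prod_je^{tX_j}$, $|t|\le1$, have cost $\preceq\ell$, then $\cost(\sum_jX_j)\preceq\Lambda\ell$.
\item[(ii)] Let $X,Y$ be bounded tame $\g$-valued maps, let $R\ge1$ be an integer, and let $\alpha_k\in\R$ satisfy $\sum|\alpha_k|\le\la^{o(1)}$. Then
$\cost\big(\sum_{|k|\le R}\alpha_ke^{kX}Ye^{-kX}\big)\preceq R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For each $p$, Suzuki's formula \cite{Suz} is a product $S_p(t)$ that agrees with $\exp(t\sum X_j)$ up to order $p$ at $t=0$. Its factors are ordered products $\prod_je^{ctX_j}$, with $|c|\le1$, or their inverses, and their number depends only on $p$. All factors are unitary, so Taylor's formula bounds the error by $C_p(\Lambda|t|)^{p+1}$. Use $S_p(t/q)^q$ with $q=\lceil\Lambda\la^\eps\rceil$ and $p$ large.

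(ii) The ordered product telescopes:
\[
\prod_{k=-R}^Re^{kX}e^{t\alpha_kY}e^{-kX}=e^{-RX}\Big(\prod_{k=-R}^Re^{t\alpha_kY}e^{X}\Big)e^{-(R+1)X}.
\]
Its cost is $\preceq R$, and (i) applies.
\end{proof}

\subsection{A first change of variables}

Let $\mathcal L$ be the Lie subalgebra of $C^0(\Theta,\g)$ generated by the $A_j$. The next lemma is a variant of the Stone--Weierstrass theorem for fields of operators \cite{Fell}.

\begin{lemma}\label{SW}
The algebra $\mathcal L$ is dense in $C^0(\Theta,\g)$.
\end{lemma}

\begin{proof}
Let $\mathcal A\subset C^0(\Theta,\operatorname{End}\g)$ be the closed unital algebra generated by $\ad\mathcal L$. It preserves $\bar{\mathcal L}$. It is stable under transposition for an invariant scalar product, and under continuous functional calculus of its symmetric elements.

Let $\theta\ne\theta'$. By (b), there are $X_k\in\mathcal L$ that form an orthonormal basis at $\theta$ and vanish at $\theta'$. The operator $\sum_k\ad_{X_k}^2$ is a nonzero scalar at $\theta$. A suitable function of it equals ${\rm Id}$ near $\theta$ and $0$ near $\theta'$. Taking finite products, we find an element of $\mathcal A$ that equals ${\rm Id}$ near $\theta$ and vanishes outside any given neighborhood of $\theta$.

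Choose finitely many such elements $c_i$, attached to points $\theta_i$, with $q=\sum c_i^\top c_i\ge{\rm Id}$. The elements $\pi_i=q^{-1/2}c_i^\top c_iq^{-1/2}$ are nonnegative, have small supports, and sum to ${\rm Id}$. Hence $\sum a(\theta_i)\pi_i$ approximates $a\,{\rm Id}$, for any given $a\in C^0(\Theta,\R)$. So $\bar{\mathcal L}$ is a $C^0(\Theta,\R)$-module. All its fibers equal $\g$, and a partition of unity concludes the proof.
\end{proof}

Conjugating all the $A_j$ by a fixed continuous map $\Theta\to{\rm U}_n$ affects neither (b) nor the density of positive words in $\F$.

\begin{lemma}\label{gauge}
The $A$-words are dense in $\F$. Moreover, after a conjugation as above, the following holds. Let $x_1,\dots,x_d:\Theta\to\R$ be the coordinates of $A_0,\dots,A_m$ in a basis of $\g$, and let $x_0=1$. Then $x_jX$ is tame, with respect to $A$-words, for all $0\le j\le d$ and $X\in\g$.
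\end{lemma}

\begin{proof}
Let $\mathfrak T$ be the set of fixed tame elements of $C^0(\Theta,\g)$. It is a vector space by Lemma~\ref{trotter}(i). We claim that
\begin{equation}\label{filter}
X,Y\in\mathfrak T\ \Longrightarrow\ \varphi(-i\ad_X)Y\in\mathfrak T
\end{equation}
for every smooth $\varphi:\R\to\C$ with $\varphi(-s)=\overline{\varphi(s)}$. Indeed, after rescaling $X$ and modifying $\varphi$ away from the spectrum, we may assume that $\varphi$ is $2\pi$-periodic. Its Fourier coefficients are real and rapidly decreasing. Truncate the series at $|k|\le\la^\eps$ and apply Lemma~\ref{trotter}(ii).

The choice $\varphi(s)=is$ shows that $\mathfrak T$ is a Lie algebra, so $\mathcal L\subset\mathfrak T$. By Lemma~\ref{SW}, every $e^X$ with $X\in C^0(\Theta,\g)$ is a limit of $A$-words. These exponentials generate $\F$, which proves the first assertion.

Fix $h_1,\dots,h_n$ with zero sum such that the differences $h_j-h_k$, $j\ne k$, are pairwise distinct. Choose $X\in\mathcal L$ uniformly close to $i\operatorname{diag}(h_j)$. After a continuous conjugation, $X$ is diagonal. Next choose $Y\in\mathcal L$ whose entries $y_j=Y_{j,j+1}$ never vanish. After a diagonal conjugation, $y_j>0$.

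Let $S_j=e_{j,j+1}-e_{j+1,j}$ and $S_j'=i(e_{j,j+1}+e_{j+1,j})$, where the $e_{j,k}$ are the matrix units. Applying \eqref{filter} with $\varphi$ supported near $\pm(h_j-h_{j+1})$, we get $y_jS_j,\,y_jS_j'\in\mathfrak T$. The matrix $S_j'$ is a sum of eigenvectors of $-i\ad_{y_jS_j}$ with eigenvalues $\pm2y_j$. Taking $\varphi(s)=2/|s|$ on the range of $\pm2y_j$, we obtain $S_j'\in\mathfrak T$, and likewise $S_j\in\mathfrak T$. So $\mathfrak T$ contains all constants.

It follows that $\mathfrak T$ is invariant under the associative algebra generated by $\ad\g$. The adjoint representation is absolutely irreducible, so this algebra is $\operatorname{End}\g$ by Burnside's theorem. Applying it to $A_0,\dots,A_m$ gives all the maps $x_jX$.
\end{proof}

By (b), the map $(x_1,\dots,x_d)$ is injective, and we identify $\Theta$ with a compact subset of $\R^d$.

Let $\mathfrak b$ be a basis of $\g$ consisting of matrices $i\sigma_x,i\sigma_y,i\sigma_z$ placed in $2\times2$ blocks. For $X\in\mathfrak b$ there are $X',X''\in\g$ such that
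\begin{equation}\label{rot}
e^{sX'}Xe^{-sX'}=\cos (s)X+\sin (s)X'',\qquad e^{sX'}X''e^{-sX'}=\cos (s)X''-\sin (s)X.
\end{equation}
On any Euclidean space, with coordinates $x_j$ and $x_0=1$, we call \emph{elementary letters} the maps
\[
e^{tx_jX},\qquad |t|\le1,\quad X\in\mathfrak b .
\]
From now on, costs refer to this alphabet. We use them for maps defined on subsets of a fixed bounded set, in particular on subsets of $G\subset\R^{2n^2}$. Constant maps have bounded cost. On $\Theta$, the two alphabets define the same costs, by Lemmas~\ref{trotter}(i) and~\ref{gauge}.

\subsection{Idea of the proof}\label{sec:idea}

We first reverse time on small subsets $K$ of $\Theta$. We then show that prescribed operations can be performed on all of $\Theta$, at the price of an unwanted factor $D$ attached to each of them. This factor is tame, and it is the identity on $K$. After $L$ operations supported in $K$, interlaced with constant rotations, the unwanted factors add up to $F\circ D$, where $F$ is a map of the following type.

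\begin{definition}
A \emph{pattern} of degree $N\ge1$ is a map $G\to G$ of the form
$W\mapsto g_0Wg_1Wg_2\cdots Wg_N$, with $g_j\in G$.
\end{definition}

Products and compositions of patterns are patterns. No pattern is close to a constant, since it acts on $\pi_3(G)=\Z$ as multiplication by its degree. We shall prove, however, that $F$ can be chosen so that $F\circ D$ has cost much smaller than $L$. The $L$ useful operations are then enough to cancel the unwanted factors that they produce.

\subsection{Rules for estimating costs}

For a real function $a$, we write $\cost(a)\preceq\ell$ if $\cost(aX)\preceq\ell$ for all $X\in\mathfrak b$. For $R\ge1$, a map is \emph{$R$-smooth} if it is the restriction of a map $f$ on the ambient space satisfying $|\partial^\alpha f|\le C_\alpha R^{|\alpha|}$ for all $\alpha$, with $C_\alpha$ independent of $\la$. By a cutoff, it suffices to have these bounds on the $1/R$-neighborhood of the domain. For a domain in $G$, it suffices to have them on its $1/R$-neighborhood in $G$, by a tubular retraction.

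\begin{lemma}\label{rules}
In the following statements, $C$ depends only on the ambient dimension.
\begin{enumerate}
\item[(i)] If $\cost(f)\preceq\ell$ and the coordinates of $\psi$ have cost $\preceq\ell'$, then $\cost(f\circ\psi)\preceq\ell\ell'$.
\item[(ii)] An $R$-smooth map with values in $\R$ or $\g$ has cost $\preceq R^C$.
\item[(iii)] On $[-1,1]$, the functions $\cos Rx$ and $\sin Rx$ have cost $\preceq R$. So has any function that is $R$-smooth on $\R$ with total variation $O(1)$.
\item[(iv)] Let $\Omega$ be convex. If $f:\Omega\to G$ has cost $\preceq\ell$ on $\Omega\cap B(z,1/R)$ for all $z\in\Omega$, then $\cost(f)\preceq R^C\ell$ on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Substitute $\psi$ in each letter.

(ii) We use Fourier synthesis, as in \cite{PK}. By Lemma~\ref{trotter}(i), it suffices to treat a real function. Cut it off outside a fixed ball of the ambient space $\R^{d'}$ and expand it in a Fourier series on a fixed cube. The frequencies larger than $R_1=R\la^\eps$ contribute a term $\simeq0$. There remain $O(R_1^{d'})$ terms with bounded coefficients. By \eqref{rot},
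\[
2\cos(s)X=e^{sX'}Xe^{-sX'}+e^{-sX'}Xe^{sX'}.
\]
Taking $s$ affine in $x$, we see that each term has cost $\preceq R_1$. Lemma~\ref{trotter}(i) gives the bound $R_1^{2d'+1}$, and $\eps$ is arbitrary.

(iii) The first assertion was just proved. In the second, cut the function off inside $(-\pi,\pi)$. Its Fourier coefficients are then $O(1/(1+|k|))$, so the sum of their moduli over $|k|\le R\la^\eps$ is $O(\log\la)$. Apply \eqref{rot} and Lemma~\ref{trotter}(ii) to the pairs $(xX',X)$ and $(xX',X'')$.

(iv) Fix a small $\eps>0$. Take an $R$-smooth partition of unity $\rho_1,\dots,\rho_J$ on $\Omega$, with bounded overlap, with supports of diameter at most $\eps/R$, and with $J=O(R^{d'})$. Let $q=\lceil R/\eps\rceil$, and let $\chi_1,\dots,\chi_{qJ}$ be the list $\rho_1/q,\dots,\rho_J/q$ repeated $q$ times. Each partial sum of this list is within $1/q$ of a constant on $\Omega$. Choose $z_0\in\Omega$ and set
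\[
\psi_i(z)=z_0+(\chi_1+\dots+\chi_i)(z)\,(z-z_0).
\]
These are $R$-smooth maps $\Omega\to\Omega$, with $\psi_0=z_0$ and $\psi_{qJ}={\rm id}$. The maps $\psi_{i-1}$ and $\psi_i$ agree off the support of $\chi_i$, and they send this support into a common ball of radius $1/R$. Let $w_i$ be a word of length at most $\la^{o(1)}\ell$ representing $f$ on that ball. Then
\[
(f\circ\psi_{i-1})^{-1}(f\circ\psi_i)\simeq(w_i\circ\psi_{i-1})^{-1}(w_i\circ\psi_i)\quad\text{on all of }\Omega .
\]
Multiply over $i$ and use (i) and (ii).
\end{proof}

Through the exponential chart, (iv) also applies when $\Omega$ is a small ball of $G$, or the product of such a ball with a convex set.

\subsection{Local time reversal}

A fixed compact set $K\subset\Theta$ is called \emph{reversible} if every $A$-word, and hence every element of $\F$, is a uniform limit on $K$ of positive words. The empty set is reversible, and so is every closed subset of a reversible set.

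Let $\omega_1=I,\omega_2,\dots,\omega_{n^2}\in G$ be the products of the clock and shift matrices, normalized to have determinant one. They satisfy $\sum_j\omega_j^{-1}X\omega_j=0$ for $X\in\g$. A first-order expansion gives a constant $C_*$ such that, for $V,p_j\in G$,
\begin{equation}\label{twirl}
\max_j|p_j-\omega_j|\le\eta\ \Longrightarrow\ \Big|\prod_{j=1}^{n^2}p_j^{-1}Vp_j-I\Big|\le C_*\big(\eta+|V-I|\big)|V-I| .
\end{equation}
Self-correcting products of this kind are used for inverse-free compilation in \cite{BG,SCHL}.

\begin{lemma}\label{local}
Let $K$ be reversible.
\begin{enumerate}
\item[(i)] For every $\theta\in\Theta$, the set $K\cup\{\theta\}$ has a reversible neighborhood in $\Theta$.
\item[(ii)] For every tame $f:\Theta\to G$, there is a positive word $w$ with $\la^{o(1)}$ letters such that $w\simeq f$ on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a positive word \emph{complete} if it contains all the letters $e^{A_j}$. If $V=ve^{A_j}v'$ is positive and $t\in[0,1]$, then
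\begin{equation}\label{inv}
e^{(1-t)A_j}v'v=e^{-tA_j}\,v^{-1}Vv
\end{equation}
is a positive word at distance $|V-I|$ from $e^{-tA_j}$. A compact set is therefore reversible if and only if complete words approximate $I$ on it.

Fix $\eta<1/(2C_*)$. Since $K$ is reversible, successive concatenations give a complete word $V_0$ with prefixes $p_1,\dots,p_{n^2}$, the first one empty, such that
\[
|p_j-\omega_j|<\eta,\qquad|V_0-I|<\eta\qquad\text{on }K.
\]
These inequalities persist on a compact neighborhood $K'$ of $K$. Define $V_{k+1}=\prod_jp_j^{-1}V_kp_j$. If $V_k$ is a positive word beginning with $V_0$, then each factor is a cyclic rotation of $V_k$, and the first factor is $V_k$. So $V_{k+1}$ is again a positive word beginning with $V_0$.

The length of $V_k$ is $O(n^{2k})$, and \eqref{twirl} gives $|V_k-I|\le(2C_*\eta)^k\eta$ on $K'$. Thus $K'$ is reversible. Since $\eta$ can be taken arbitrarily small, \eqref{inv} also shows that, for each $\eps>0$, every letter is approximated on $K$ within $\delta$ by a positive word of length $O(\delta^{-\eps})$. This proves (ii).

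For (i), it remains to see that $K\cup\{\theta\}$ is reversible. Let $\eps>0$. By compactness, there is $q_0$ such that every $g\in G$ satisfies $|g^q-I|<\eps$ for some $1\le q\le q_0$. Take a complete word $V$ with $|V-I|<\eps/q_0$ on $K$. One of its first $q_0$ powers is within $\eps$ of $I$ on $K\cup\{\theta\}$.
\end{proof}

\subsection{Operations up to a common factor}

A map $f:\Theta\to G$ is called \emph{admissible} if $f\simeq w$ on all of $\Theta$ for some positive word $w$.

\begin{definition}
A fixed set $\E\subset\F$ is \emph{absorbable} if, for every tame $\gamma$, there is a tame $W$ such that $W\gamma f\gamma^{-1}$ is admissible for all $f\in\E$.
\end{definition}

\begin{proposition}\label{absorb}
Every finite product of sets $\{e^{taX}\mid |t|\le1\}$, with $a$ a fixed smooth function and $X\in\mathfrak b$, is absorbable.
\end{proposition}

\begin{proof}
The product of two absorbable sets $\E_1,\E_2$ is absorbable. Indeed, let $W_2$ correspond to $(\E_2,\gamma)$ and $W_1$ to $(\E_1,W_2\gamma)$. Then
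\[
W_1W_2\,\gamma f_1f_2\gamma^{-1}=\big(W_1(W_2\gamma)f_1(W_2\gamma)^{-1}\big)\big(W_2\gamma f_2\gamma^{-1}\big).
\]
By Lemma~\ref{local}(i) and a partition of unity, it suffices to treat one set $\{e^{taX}\}$ for which $K=\Theta\cap\operatorname{supp}a$ lies in the relative interior of a reversible set $K'$.

\emph{One value of $t$.} Let $|t|\le1$ and $f=\gamma e^{taX}\gamma^{-1}$. By Lemma~\ref{local}(i), the complement of the interior of $K'$ is covered by compact sets $K_1,\dots,K_k$, disjoint from $K$, such that each $K\cup K_i$ is reversible. Let $\chi$ be a fixed smooth function equal to $1$ on $K$ and to $0$ on all the $K_i$.

We construct tame positive words by Lemma~\ref{local}(ii). Let $v_0=I$, and choose $w_0\simeq\gamma\exp((-2)^{-k}taX)\gamma^{-1}$ on $K'$. For $i=1,\dots,k$, choose $z_i$ such that
\[
b_i:=z_iv_{i-1}\simeq\gamma e^{\pi\chi X'}\gamma^{-1}\quad\text{on }K\cup K_i ,
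\]
and apply Mal'cev's substitution \cite{Mal}:
\[
v_i=v_{i-1}z_iw_{i-1},\qquad w_i=w_{i-1}z_iv_{i-1}.
\]
The ratios $\phi_i=v_i^{-1}w_i$ satisfy
\[
\phi_i=\phi_{i-1}^{-1}\,b_i^{-1}\,\phi_{i-1}\,b_i .
\]
On $K$ we get $\phi_i\simeq\phi_{i-1}^{-2}$ by \eqref{rot}. On $K_i$ we have $b_i\simeq I$, so $\phi_i\simeq I$. Moreover, $\phi_i\simeq I$ on any set where $\phi_{i-1}\simeq I$, in particular on $K'\setminus K$. Hence $\phi_k\simeq f$ on all of $\Theta$.

Finally, take a tame positive word $z\simeq v_k^{-1}$ on $K$ and put $W=zv_k$. Then $W$ is tame, both $W$ and $Wf\simeq zw_k$ are admissible, and $W\simeq I$ on $K$.

\emph{All values of $t$.} Apply this construction to $t_0=-1$ and to $t_j=2^{1-j}$ for $1\le j\le(\log\la)^2$, obtaining $f_j$ and $W_j$. Since $W_j\simeq I$ on $K$ and $f_i=I$ off $K$, we have $W_jf_i\simeq f_iW_j$. The product $W=\prod_jW_j$ is tame, and $W\prod_{j\in J}f_j$ is admissible for every set of indices $J$. The sums $\sum_{j\in J}t_j$ approximate every $t\in[-1,1]$ with an error $\simeq0$.
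\end{proof}

\subsection{Patterns of low cost}

This part concerns only the group $G$, and it is the core of the proof. We use the convention $\dist(\cdot,\emptyset)=1$.

\begin{definition}
A fixed compact set $Z\subset G$ has property $\mathcal Q$ if there is $C_0\geq 2$ for which the following holds. For every $B>0$ there is a pattern $\Phi$ of degree $N$, with $\la^B\le N\le\la^{O(1)}$, such that
\[
\cost(\Phi)\preceq N\la^{-B}
\]
on every ball of $G$ of radius $\la^{-C_0}$ whose center is at distance at least $1/\la$ from $Z$.
\end{definition}

\begin{proposition}\label{quiet}
The empty set has property $\mathcal Q$.
\end{proposition}

We first prove the property for a set of codimension at least two, and then shrink this set. We need three standard facts on a compact real algebraic set $Z$ \cite[Chapters 2 and 3]{RAG}.
\begin{enumerate}
\item[(R1)] (\L ojasiewicz) For every polynomial $J$ there are $c,\kappa>0$ such that $|J(W)|\ge c\dist(W,Z\cap\{J=0\})^\kappa$ on $Z$.
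\item[(R2)] If $Z\ne\emptyset$, there is a point of $Z$ at which the differentials of the polynomials vanishing on $Z$ have a common kernel of dimension $\dim Z$.
\item[(R3)] Every decreasing sequence of algebraic subsets of $Z$ is stationary.
\end{enumerate}

\subsubsection{An adiabatic pattern}

Let $\Delta(W)=\det(e_1,We_1,\dots,W^{n-1}e_1)$ and $Z_0=\{W\in G\mid\Delta(W)=0\}$. A matrix belongs to $Z_0$ exactly when it preserves a complex line in $e_1^\perp$. Hence
\[
\dim Z_0\le2(n-2)+(n-1)^2=\dim G-2 .
\]
The next proof uses the cyclic permutation of eigenvectors produced by a loop of rank-one perturbations, which was described by Tanaka and Miyamoto \cite{TM}.

\begin{lemma}\label{base}
The set $Z_0$ has property $\mathcal Q$.
\end{lemma}

\begin{proof}
Let $\dist(W,Z_0)\ge1/(2\la)$. By (R1), $\gamma:=|\Delta(W)|\ge\la^{-C}$ for a fixed $C$. For $s\in[0,1]$ put $W_s=W\operatorname{diag}(e^{2\pi is},1,\dots,1)$. For $k\geq1$, the vector $W_s^ke_1-e^{2\pi is}W^ke_1$ is a combination of $We_1,\dots,W^{k-1}e_1$. Thus $|\Delta(W_s)|=\gamma$. If $z_j$ and $v_j$ are the eigenvalues and orthonormal eigenvectors of $W_s$, Vandermonde's formula gives
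\[
\gamma=\prod_j|\langle v_j,e_1\rangle|\prod_{j<k}|z_j-z_k| .
\]
So all gaps are at least $c\gamma$, and the spectral projectors $\Pi_j(s)$ have $k$-th derivative $O(\gamma^{-k})$.

Write $z_j(s)=e^{i\vartheta_j(s)}$, $j\in\Z$, with $\vartheta_j$ continuous, $\vartheta_j<\vartheta_{j+1}$, and $\vartheta_{j+n}=\vartheta_j+2\pi$. Since $W_1=W_0$, there is an integer $k$ with $\vartheta_j(1)=\vartheta_{j+k}(0)$ for all $j$. Since $\det W_s=e^{2\pi is}$, the sum $\vartheta_1+\dots+\vartheta_n$ increases by $2\pi$, so $k=1$. Hence $\Pi_j(1)=\Pi_{j+1}(0)$.

Let $V=W_1W_{(q-1)/q}\cdots W_{1/q}$, with $q$ a large integer. Set
\[
\tilde\Pi_j=\Pi_j+\frac1q\sum_{k\ne l}\frac{\Pi_k\Pi_j'\Pi_l}{1-\bar z_kz_l}.
\]
Using $\Pi_k\Pi_j'\Pi_k=0$, we find
\[
W_s^{-1}\tilde\Pi_j(s)W_s=\tilde\Pi_j(s)-\tfrac1q\Pi_j'(s)=\tilde\Pi_j(s-\tfrac1q)+O(\gamma^{-3}q^{-2}).
\]
Iterating this identity gives $V^{-1}\Pi_{j+1}(0)V=\Pi_j(0)+O(\eta)$, where $\eta=\gamma^{-3}/q$. Thus, in an eigenbasis of $W$, the matrix $V$ is a weighted cyclic shift up to $O(\eta)$, and $V^n$ is scalar up to $O(\eta)$.

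Multiply each $W_s$ by $e^{-2\pi is/n}$, so that $W\mapsto V$ becomes a pattern. Then $V^n$ is within $O(\eta)$ of an $n$-th root of unity, and $V^{n^2}=I+O(\eta)$. Take $q=\lceil\la^{3C+B+1}\rceil$, so that $\eta\le1/\la$. Compose $V^{n^2}$ with $\lceil\log\log\la\rceil$ iterates of the pattern $W\mapsto\prod_j\omega_j^{-1}W\omega_j$. By \eqref{twirl}, each iterate squares the error, up to a constant. The resulting pattern $\Phi$ has degree between $\la^B$ and $\la^{O(1)}$, and $\Phi\simeq I$ on $\{\dist(\cdot,Z_0)\ge1/(2\la)\}$. The property holds with $C_0=2$.
\end{proof}

\subsubsection{The elimination procedure}

We now multiply many translates of a pattern. Near a regular point of $Z$, at most one of them is expensive at any given place. A single evaluation of the pattern, at a suitably folded argument, then accounts for all of them. This is in the spirit of Uhlig's mass production theorem for Boolean circuits \cite{Uhl}.

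\begin{lemma}\label{elim}
Let $Z\subset G$ be a nonempty algebraic set with property $\mathcal Q$, and let $p:G\to\R^2$ be a polynomial map vanishing on $Z$. For $X_1,X_2\in\g$ of norm one, set
\[
e(s)=e^{s_2X_2}e^{s_1X_1},\qquad J(W)=\det\partial_s\,p(We(s))\big|_{s=0}.
\]
Then $Z'=Z\cap\{J=0\}$ has property $\mathcal Q$.
\end{lemma}

\begin{proof}
By (R1), there is $\kappa\ge1$ such that, for $\tau$ large, $|J|\ge\tau^{-\kappa}$ at all points of $Z$ at distance at least $1/(2\tau)$ from $Z'$. For a small fixed $a\in(0,1/(20\kappa))$, put
\[
\tau=\la^a,\quad\delta=\tau^{-\kappa},\quad r=\delta^4,\quad R=\la^{1/2},\quad\mu=\Big\lfloor\frac{rR}{2\pi}\Big\rfloor,\quad s^j=\Big(\frac{2\pi j}R,0\Big).
\]
Let $\Phi$, of degree $N$, be given by property $\mathcal Q$ for $Z$ and an exponent $B\geq 1$. The new pattern is
\[
F(W)=\prod_{j=1}^\mu\Phi\big(We(-s^j)\big),
\]
and its degree is $\mu N$. In this proof, the exponents denoted by $C$ may change from line to line, but they never depend on $a$ or $B$. We call a map \emph{cheap} if its cost is $\preceq N\la^{C-B}$.

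Let $\B\subset G$ be a ball of radius $r$ whose center is at distance at least $1/\tau$ from $Z'$. We shall find $b>0$, independent of $a$ and $B$, such that, for $a$ small and $B$ large,
\begin{equation}\label{goal}
\cost(F)\preceq\tau^CNR\la^{-b}\quad\text{on }\B .
\end{equation}
The right-hand side is $O(\mu N\tau^{C+4\kappa-b/a})$. The relations $\simeq$ and $\preceq$ are unchanged if $\tau$ replaces $\la$ as the large parameter. Since $b/a$ is arbitrarily large, \eqref{goal} gives property $\mathcal Q$ for $Z'$, with the constant $4\kappa$ in place of $C_0$.

If the center of $\B$ is at distance at least $3r$ from $Z$, then all the balls $\B e(-s^j)$ are at distance at least $r\ge1/\la$ from $Z$. In this case $F$ is cheap on $\B$ by Lemma~\ref{rules}, and \eqref{goal} holds. We may therefore assume that some $W_*\in Z$ lies within $3r$ of the center. Then $|J(W_*)|\ge\delta$.

\medskip\noindent\emph{Step 1: transversal coordinates.}
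The differential of $s\mapsto p(W_*e(s))$ at $0$ has an inverse of norm $O(1/\delta)$. It changes by $O(\delta^2)$ when $W_*$ and $s$ move by $O(\delta^2)$. Also, $|p(W)|=O(r)$ for $|W-W_*|\le10r$. For such $W$, the contraction principle gives a unique $\zeta(W)$ in the disc $\D=\{|s|\le\delta^2\}$ such that
\[
y(W):=We(\zeta(W))^{-1}\quad\text{satisfies}\quad p(y(W))=0 .
\]
We have $\zeta=O(\delta^3)$, and implicit differentiation bounds its derivatives of order $k$ by $O(\delta^{-2k})$. So $\zeta$ and $y$ are $r^{-1}$-smooth on $\B$.

For $|s|\le3\delta^2$, the same estimate on the differential gives $|p(y(W)e(s))|\ge c\delta|s|$. Since $p$ is Lipschitz and vanishes on $Z$, the point $y(W)e(s)$ is at distance at least $1/\la$ from $Z$ when, in addition, $|s|\ge\la^{-2/3}$. Define
\[
\Psi(s,W)=\Phi(y(W)e(s)).
\]
The map $(s,W)\mapsto y(W)e(s)$ is $\la$-smooth, so it sends balls of radius $\la^{-C_0-2}$ into balls of radius $\la^{-C_0}$. By Lemma~\ref{rules}(i), (ii), and (iv),
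\begin{equation}\label{off}
\Psi\text{ is cheap on }\Omega\times\B\text{ for every convex }\Omega\subset\{\la^{-2/3}\le|s|\le3\delta^2\}.
\end{equation}
Since $e(s)e(-s^j)=e(s-s^j)$, we have $F(W)=\hat F(\zeta(W),W)$, where
\[
\hat F(s,W)=\prod_{j=1}^\mu\Psi(s-s^j,W),\qquad(s,W)\in\D\times\B .
\]
Substituting $s=\zeta(W)$ multiplies costs by $\tau^C$. It thus suffices to prove that $\cost(\hat F)\preceq NR\la^{-b}$.

\medskip\noindent\emph{Step 2: the folding map.}
Identify $\R^2$ with $\C$. Fix a smooth nondecreasing function $\beta$ with $\beta(t)=t$ near $0$ and $\beta(t)=\pm1$ for $\pm t\ge2$. Fix a smooth map $\varrho:\C\to\C$ that vanishes only at $0$ and equals $-i\log(1+iz)$ near $0$; it is obtained by interpolating between this germ and the identity. Set
\begin{align*}
\vartheta(t)&=2-\beta(t-\pi)+\beta(t-2\pi\mu-\pi),\\
\Sigma(s)&=\varrho\Big(-i\big(e^{is_1-\beta(s_2)-\vartheta(s_1)}-1\big)\Big).
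\end{align*}
On $[2\pi j-1,2\pi j+1]$, the function $\vartheta$ equals $0$ if $1\le j\le\mu$, and it equals $2$ for the other integers $j$. So the zeros of $\Sigma$ are exactly the points $(2\pi j,0)$, $1\le j\le\mu$.

Put $\sigma(s)=\Sigma(Rs)/R$. There are constants $\eps_0\in(0,1/2)$ and $c>0$, independent of $\la$, such that:
\begin{itemize}
\item $\sigma=O(1/R)$, and $\sigma$ has Lipschitz constant $O(1)$;
\item $\sigma(s)=s-s^j$ on the disc $\D_j=\{|s-s^j|\le2\eps_0/R\}$, for $1\le j\le\mu$;
\item $|\sigma(s)|\ge c/R$ if $|s-s^j|\ge\eps_0/R$ for all $1\le j\le\mu$.
\end{itemize}
Moreover, $\Sigma(Rs)$ is a fixed smooth function of $\cos Rs_1$, $\sin Rs_1$, $\beta(Rs_2)$, and $\vartheta(Rs_1)$. By Lemma~\ref{rules}(i)--(iii), its coordinates have cost $\preceq R$. We define the folded pattern by
\[
P(s,W)=\Psi(\sigma(s),W).
\]

\medskip\noindent\emph{Step 3: $\hat F$ equals $P$ up to cheap factors.}
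On $\D_j\times\B$ we have $\hat F=\Lambda_jP\Gamma_j$, where
\[
\Lambda_j=\prod_{i<j}\Psi(s-s^i,W),\qquad\Gamma_j=\prod_{i>j}\Psi(s-s^i,W).
\]
Both factors are cheap on $\D_j\times\B$ by \eqref{off}. Take a word representing $\Lambda_j$ there. Multiply the exponent of each of its letters by an $R$-smooth cutoff that equals $1$ on $\D_j$ and is supported in $\{|s-s^j|<\pi/R\}$. These supports are disjoint. The product $\Lambda$ of the $\mu$ resulting maps is cheap on $\D\times\B$, and $\Lambda\simeq\Lambda_j$ on $\D_j\times\B$.

Set $\Gamma=P^{-1}\Lambda^{-1}\hat F$. Let $\Omega$ be the intersection of $\D$ with a disc of radius $1/\la$. There are two cases.
\begin{itemize}
\item If $\Omega\subset\D_j$ for some $j$, then $\Gamma\simeq\Gamma_j$ on $\Omega\times\B$, so $\Gamma$ is cheap there.
\item Otherwise, $\Omega$ is at distance at least $\eps_0/R$ from every $s^j$. Then $\sigma(\Omega)$ lies in a disc of radius $O(1/\la)$ at distance at least $c/(2R)$ from the origin. By \eqref{off} and Lemma~\ref{rules}, both $\hat F$ and $P$ are cheap on $\Omega\times\B$, and so is $\Gamma$.
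\end{itemize}
By Lemma~\ref{rules}(iv), $\Gamma$ is cheap on $\D\times\B$. For $B$ large, we conclude that
\begin{equation}\label{fact}
\hat F=\Lambda P\Gamma,\qquad\cost(\Lambda)\preceq N,\quad\cost(\Gamma)\preceq N .
\end{equation}

\medskip\noindent\emph{Step 4: the cost of $P$.}
Estimating the factors of $\Phi$ one at a time would cost at least $R$ for each of them, which is too much. We pay this price only once per block. Let $\nu=\lfloor\la^b\rfloor$ with $b\le1/4$. Write $\Phi$ as a product of $O(N/\nu)$ patterns $h$ of degree at most $\nu$. For $y\in G$ and $\xi\in\R^2$,
\[
h(y)^{-1}h\big(ye(\xi/\nu)\big)=\prod_k\gamma_k(y)^{-1}e(\xi/\nu)\gamma_k(y),
\]
where $\gamma_k(y)$ is the part of $h(y)$ following the $k$-th occurrence of $y$.

Each factor on the right is $I+O(|\xi|/\nu)$. For bounded $\xi$, its derivatives $\partial_\xi^\alpha\partial_y^{\alpha'}$ of positive order, taken along $G$ in the variable $y$, are $O(\nu^{|\alpha'|-1})$. All factors are unitary and there are at most $\nu$ of them. By Leibniz's rule, for $\xi$ in a small fixed disc, the product equals $\exp Y(\xi,y)$ with
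\[
|\partial_\xi^\alpha\partial_y^{\alpha'}Y|\le C_{\alpha,\alpha'}\,\nu^{|\alpha'|}.
\]
In particular, the Taylor coefficients $Y_\alpha(y)$ of $Y$ at $\xi=0$ are $\nu$-smooth.

Now take $\xi=\nu\sigma(s)=(\nu/R)\Sigma(Rs)$, which is $O(\la^{-1/4})$, and $y=y(W)$. For each fixed $k$,
\begin{equation}\label{taylor}
h\big(ye(\sigma(s))\big)=h(y)\exp\Big(\sum_{|\alpha|\le4k}\xi^\alpha Y_\alpha(y)\Big)+O(\la^{-k}).
\end{equation}
Regard the exponential as a function of the independent bounded variables $\xi$ and $(Y_\alpha)_{|\alpha|\le4k}$. Its exponent is a fixed polynomial, so it is tame by Lemma~\ref{rules}(ii). The coordinates of $\xi$ have cost $\preceq R$ by Step 2. The coordinates of $Y_\alpha\circ y$ have cost $\preceq(\nu\tau)^C$, with $C$ independent of $k$ and $b$. Finally, $y$ is the product of $W_*$ and the exponential of an $r^{-1}$-smooth map, so $\cost(h\circ y)\preceq\nu\tau^C$.

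Fix $b$ so small that $(\nu\tau)^C\le R$ whenever $a\le b$. Then the main term in \eqref{taylor} has cost $\preceq R$. Since $k$ is arbitrary, so has the left-hand side. Adding over the blocks gives
\[
\cost(P)\preceq NR\la^{-b}.
\]
Together with \eqref{fact}, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{quiet}]
By Lemma~\ref{base} and (R3), there is a minimal algebraic set $Z\subset Z_0$ with property $\mathcal Q$. Suppose that $Z\ne\emptyset$. Since $\dim Z\le\dim G-2$, fact (R2) gives two polynomials vanishing on $Z$ whose differentials along $G$ are independent at some point of $Z$. We can therefore choose $p,X_1,X_2$ in Lemma~\ref{elim} so that $J$ does not vanish at this point. Then $Z'\subsetneq Z$, contradicting minimality.
\end{proof}

\begin{corollary}\label{cheap}
There is a pattern $F(W)=Wg_1\cdots Wg_L$, with $\la\le L\le\la^{O(1)}$ and $F(I)=I$, such that $\cost(F\circ D)\preceq L/\la$ for every tame $D:\Theta\to G$.
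\end{corollary}

\begin{proof}
Let $F$, of degree $L$, be given by Proposition~\ref{quiet} for an exponent $B$. Multiplying it by constants on both sides, we may assume that it has the stated form.

Since $F$ is $L$-Lipschitz, we may replace $D$ by an elementary word with $\la^{o(1)}$ letters. This word is defined and $\la^{o(1)}$-smooth on a fixed cube containing $\Theta$. Hence $F\circ D$ has cost $\preceq L\la^{-B}$ on each ball of radius $\la^{-C_0-1}$ in that cube. Lemma~\ref{rules}(iv) gives $\cost(F\circ D)\preceq L\la^{C-B}$, where $C$ depends only on $d$ and $C_0$. Take $B=C+1$.
\end{proof}

\subsection{Conclusion of the proof}

By Lemma~\ref{gauge}, it suffices to show that every fixed $A$-word $M_F$ is admissible.

Using Lemma~\ref{local}(i), choose a fixed smooth partition of unity $\chi_1,\dots,\chi_k$ on $\Theta$ and fixed smooth functions $\tilde\chi_i$, equal to $1$ on $\operatorname{supp}\chi_i$, such that each $K_i=\Theta\cap\operatorname{supp}\tilde\chi_i$ is reversible. Put $\rho_i=\chi_1+\dots+\chi_i$, with $\rho_0=0$. Let $\E_i$ be the set of the maps
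\[
e^{t\tilde\chi_i\rho_lx_jX},\qquad|t|\le1,\quad0\le l\le k,\quad0\le j\le d,\quad X\in\mathfrak b .
\]
They are equal to $I$ off $K_i$.

The set of constant maps is a finite product of sets $\{e^{tX}\mid|t|\le1\}$ with $X\in\mathfrak b$. Proposition~\ref{absorb}, with $\gamma=I$, therefore gives a tame $W$ such that $Wgpg'$ is admissible for all $g,g'\in G$ and $p\in\bigcup_i\E_i$. Multiply $W$ on the left by a tame positive word that inverts it on $K_i$. We obtain a tame $D_i$ with the same property and with $D_i\simeq I$ on $K_i$.

Let $F$ be as in Corollary~\ref{cheap}. Set $Q_i=F\circ D_i$ and $h_j=g_1\cdots g_j$, so that $h_0=h_L=I$. For any $p_1,\dots,p_L\in\E_i$,
\begin{equation}\label{payload}
\prod_{j=1}^LD_i\,h_{j-1}^{-1}p_jh_j\simeq Q_i\,p_1\cdots p_L\quad\text{on }\Theta .
\end{equation}
Indeed, both sides equal $Q_i$ off $K_i$, and both are $\simeq p_1\cdots p_L$ on $K_i$. The left-hand side is admissible. Thus $Q_ip$ is admissible whenever $p$ is a product of at most $L$ elements of $\E_i$.

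By Corollary~\ref{cheap}, there are elementary words
\[
f\simeq(Q_1\cdots Q_k)^{-1}M_F,\qquad q_i\simeq Q_{i+1}\cdots Q_k,
\]
each with at most $L\la^{-1+o(1)}$ letters. For an elementary word $w$ and a function $\chi$, let $w[\chi]$ be obtained by multiplying the exponent of each letter of $w$ by $\chi$. Set $f_i=f[\rho_{i-1}]^{-1}f[\rho_i]$. Then $f=f_1\cdots f_k$ on $\Theta$, and
\[
q_if_iq_i^{-1}=q_i[\tilde\chi_i]\;f[\tilde\chi_i\rho_{i-1}]^{-1}\,f[\tilde\chi_i\rho_i]\;q_i[\tilde\chi_i]^{-1},
\]
because $\tilde\chi_i=1$ on the support of $\chi_i$, and both sides equal $I$ elsewhere. For large $\la$, the right-hand side is a product of at most $L$ elements of $\E_i$. Consequently, the map
\[
\prod_{i=1}^kQ_i\,q_if_iq_i^{-1}\simeq Q_1\cdots Q_k\,f_1\cdots f_k\simeq M_F
\]
is admissible. Letting $\la\to\infty$, we see that $M_F$ is a uniform limit of positive words. Theorem~\ref{main} is proved. \qed

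\begin{remark}
Three features of the argument deserve mention.
\begin{enumerate}
\item The factor $Q_i$ in \eqref{payload} does not depend on $p_1,\dots,p_L$. These operations can therefore be chosen afterwards so as to cancel it, and no fixed point argument is needed.
\item Continuous time is essential. It is what makes $D$ extend to a cube in Corollary~\ref{cheap}. A discrete gate that acts nontrivially on $\pi_3$ cannot be reversed by combining it with constant gates.
\item The adiabatic construction of Lemma~\ref{base} is specific to ${\rm SU}_n$. We leave open the extension of Theorem~\ref{main} to the other compact simple Lie groups.
\end{enumerate}
\end{remark}

\end{document}
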